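\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ul}{\underline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Trapped Solutions Of The Energy-Critical Klein-Gordon Equation]
{Trapped Solutions Above The Ground State Energy For The Energy-Critical Klein-Gordon Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study real-valued finite energy solutions of
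\[
\partial_{tt}u-\Delta u+u=|u|^{\frac{4}{d-2}}u,\qquad x\in\R^d,\quad d\in\{3,4,5\}.
\]
Up to and including the energy of the ground state $W$ of the massless equation, every forward global solution is known to scatter. We prove that this fails at every larger energy: there are solutions that concentrate a copy of $W$ in infinite time. There are also solutions that do so in finite time. Near the threshold both kinds lie in the trapped region, which the classification of Roy leaves undescribed, and we can prescribe whether they scatter or blow up in the past. In particular all nine combinations of scattering, blow-up after ejection and trapping occur. The main new ingredient is a scattering solution whose value at the origin stays positive. It holds the bubble in a potential well.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\in\{3,4,5\}$, $p:=\frac{d+2}{d-2}$ and $2^*:=p+1$. This paper is about the long-time behavior of real-valued solutions of
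\begin{equation}\label{KG}
\partial_{tt}u-\Delta u+u=f(u),\qquad f(u):=|u|^{p-1}u,
\end{equation}
in the energy space $\cH:=H^1(\R^d)\times L^2(\R^d)$. A solution on an interval $I$ is a function with $\vec u:=(u,\partial_tu)\in C(I;\cH)$ and $u\in L^p_{loc}(I;L^{2p})$ that satisfies the Duhamel formula. Its maximal interval of existence is $I(u)=(T_-(u),T_+(u))$. With $F(u):=|u|^{p+1}/(p+1)$, the conserved energy is
\[
E(\vec u):=E_{wa}(\vec u)+\frac12\int u^2\,dx,\qquad
E_{wa}(\vec u):=\int\frac{|\partial_tu|^2+|\nabla u|^2}{2}-F(u)\,dx .
\]
Here $E_{wa}$ is the energy of the wave equation $\partial_{tt}u-\Delta u=f(u)$, whose ground states are
\[
W_\lambda(x):=\lambda^{-\frac{d-2}{2}}W\Big(\frac x\lambda\Big),\qquad W(x):=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}{2}}.
\]
They do not solve \eqref{KG}. We write $E_W:=E_{wa}(W,0)$ and $\cS:=\{(\pm W_\lambda(\cdot-c),0)\}$. The distance to $\cS$ in $\dot\cH:=\dot H^1\times L^2$ is denoted by $d_\cS$, and $\cH^\epsilon:=\{\vec\phi\in\cH:\ E(\vec\phi)<E_W+\epsilon^2\}$.

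Ibrahim, Masmoudi and Nakanishi proved that a solution with $E(\vec u)\le E_W$ either scatters in both time directions or blows up in both; see \cite{IMN1} for $E<E_W$ and \cite{IMN2} for $E=E_W$. Blow-up occurs exactly when $\|\nabla u\|_2^2<\|u\|_{2^*}^{2^*}$. Roy went slightly above the threshold, following the approach of \cite{NS,KNS}.

\begin{thm}[\cite{Roy}]\label{Thm:Roy}
There are $\epsilon_*,C_*>0$, a relatively closed set $\cT\subset\cH^{\epsilon_*}$ with
\begin{equation}\label{T}
\{d_\cS^2\le3(E-E_W)\}\cap\cH^{\epsilon_*}\subset\cT\subset\{d_\cS^2\le C_*(E-E_W)\},
\end{equation}
and a continuous map $\Theta:\cH^{\epsilon_*}\setminus\cT\to\{\pm1\}$ with the following properties. For every solution with data in $\cH^{\epsilon_*}$, the set $\{t:\vec u(t)\in\cT\}$ is an interval, possibly empty. If $\Theta(\vec u(t))=1$ near an endpoint of $I(u)$, this endpoint is infinite and $u$ scatters there. If $\Theta(\vec u(t))=-1$ near an endpoint, this endpoint is finite. The four combinations of signs at the two endpoints all occur.
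\end{thm}

This is the main theorem of \cite{Roy} with the explicit choice of $\cT$ and $\Theta$ made in Section 3 of that paper, the constant $c_d$ there being small. Both $\cT$ and $\Theta$ are invariant under $(\phi_1,\phi_2)\mapsto(\phi_1,-\phi_2)$.

At each endpoint of $I(u)$, a solution with data in $\cH^{\epsilon_*}$ therefore has one of four types:
\begin{itemize}
\item type $+$ or $-$: it is eventually outside $\cT$, with $\Theta=+1$ or $\Theta=-1$;
\item type $\mathrm f$: it is eventually in $\cT$, and the endpoint is finite;
\item type $\infty$: it is eventually in $\cT$, and the endpoint is infinite.
\end{itemize}
We call the last two types \emph{trapped}. Let $A_{\sigma_1,\sigma_2}$ be the set of data of type $\sigma_1$ in the past and $\sigma_2$ in the future. Theorem \ref{Thm:Roy} does not say whether trapped solutions exist, or what they do. For the subcritical equation they scatter to the ground state \cite{NS}. Here there is no stationary state to scatter to, and the mass term pushes a bubble $W_\lambda$ towards $\lambda=0$. One might thus expect that type $\infty$ never occurs, so that global existence still implies scattering slightly above $E_W$. We show that this is false.

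Let
\[
J_d:=\Big(\max\Big\{\frac1{p-1},\,1-\frac1{2(p-1)}\Big\},\ 1-\frac1{2p}\Big).
\]
Thus $J_3=(\frac78,\frac9{10})$, $J_4=(\frac34,\frac56)$ and $J_5=(\frac34,\frac{11}{14})$. Our main result is the following.

\begin{thm}\label{Thm:Main}
Let $d\in\{3,4,5\}$ and $E_0>E_W$.
\begin{enumerate}
\item For every $\alpha\in J_d$ there are a solution $u$ of \eqref{KG} on some $[T_0,\infty)$ with $E(\vec u)=E_0$, a finite energy solution $v_L$ of the free Klein-Gordon equation, and a function $\lambda$ such that
\[
\|\vec u(t)-\vec v_L(t)-(W_{\lambda(t)},0)\|_{\dot\cH}+\|u(t)-v_L(t)\|_{2}\to0\qquad(t\to\infty).
\]
Here $\lambda(t)\sim t^{-2\alpha p}$ if $d\in\{3,5\}$, and $\lambda(t)\sim t^{-\alpha p}/\log t$ if $d=4$.

\item There are a solution $u$ with $E(\vec u)=E_0$ and $T_+(u)=0$, a pair $\vec\phi\in\cH$, and a function $\lambda(t)=o(|t|)$ such that
\[
\|\vec u(t)-\vec\phi-(W_{\lambda(t)},0)\|_{\dot\cH}\to0\qquad(t\to0^-).
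\]

\item If $E_0-E_W$ is small enough, then for all $\sigma\in\{+,-\}$ and $\tau\in\{\mathrm f,\infty\}$ the sets $A_{\sigma,\tau}$ and $A_{\tau,\sigma}$ contain data of energy $E_0$. Moreover, for every $0<\epsilon\le\epsilon_*$, some solution with data in $\cH^\epsilon$ stays in $\cT$ on all of $I(u)$.
\end{enumerate}
\end{thm}

By $(3)$, all nine combinations of $+$, $-$ and trapping occur. In particular some solutions are defined on $\R$, scatter as $t\to-\infty$, and concentrate a bubble as $t\to+\infty$. Free waves tend to zero in $L^{2^*}$, so the solutions in $(1)$ do not scatter. Together with \cite{IMN1,IMN2} this gives the exact range of the dichotomy.

\begin{cor}
Let $d\in\{3,4,5\}$ and $E_0\in\R$. The statement ``every solution of \eqref{KG} with energy $E_0$ and $T_+(u)=\infty$ scatters as $t\to\infty$'' holds if and only if $E_0\le E_W$.
\end{cor}

\begin{rem}
Parts $(1)$ and $(2)$ do not use Theorem \ref{Thm:Roy}. All our solutions are even in $x$, so they have zero momentum; those in $(1)$ are not radial. We do not describe all trapped solutions, and we do not decide which of the four sets $A_{\tau_1,\tau_2}$ with $\tau_i\in\{\mathrm f,\infty\}$ are non-empty. We also leave open whether $(1)$ holds for radial data or for $d\ge6$.
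\end{rem}

We now describe the ideas of the proof and their origin.

For the wave equation, bubbling in finite time goes back to \cite{KST}, and bubbling in infinite time to \cite{DK}; see also \cite{Pillai}. Part $(2)$ is the expected analogue of the former results. The closest work in method is that of Jendrej \cite{J1,J2}. In \cite{J1} a regular solution $v$ that is positive at the origin drives the finite-time concentration of a bubble, and the error is controlled by an energy taken relative to $v$ together with a localized virial functional, as in \cite{RS}. We borrow this point of view. We also use the compactness argument of \cite{Merle} and the shooting argument of \cite{CMM}. Chen, Holmer and Shen \cite{CHS} recently used incoming radiation to steer a stationary state of the wave equation, by a different mechanism.

Suppose that $u\approx v+W_\lambda$ and $v(t,0)\approx V(t)>0$. The mass of the bubble costs an energy of order $\lambda$, $\lambda^2|\log\lambda|$, $\lambda^2$ for $d=3,4,5$. The interaction with $v$ gains an energy of order $\lambda^{\frac{d-2}2}V$, which is larger for small $\lambda$. So $\lambda$ sees a potential well, and the bubble cannot collapse as long as its energy relative to $v$ is below $E_W$. Two difficulties remain.

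The first is to find $v$. The time frequencies of a free Klein-Gordon wave lie outside $(-1,1)$, so a non-oscillating value at the origin has to come from the nonlinearity. We superpose two free waves that rotate around an axis at the same angular speed and vanish on it. Their nonlinear interaction has a non-zero average, and the rotation removes its oscillating part at the origin (Proposition \ref{Prop:Back}).

The second is that the well disappears as $V\to0$. We solve backward in time and need the relative energy to stay negative, uniformly. A virial argument shows that the bubble cannot remain much narrower than the bottom of the well during a whole time interval (Proposition \ref{Prop:Rep}). This suffices, and no refined approximate solution is needed.

Section \ref{Sec:Not} fixes the notation. Section \ref{Sec:Main} derives Theorem \ref{Thm:Main} from five propositions, which are proved in the remaining sections.

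\section{Notation}\label{Sec:Not}

\subsection{General notation}
We write $\|\cdot\|_r$ for the norm of $L^r(\R^d)$, $r'$ for the dual exponent, $B_R:=\{|x|\le R\}$ and $X:=\langle x\rangle$. The spherical mean of $h$ about the origin is $\bar h$. A function is \emph{even} if $h(-x)=h(x)$. We fix a radial $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. We set
\[
h_{\ul\lambda}:=\lambda^{-\frac d2}h(\cdot/\lambda),\qquad\Lambda:=x\cdot\nabla+\tfrac{d-2}2,\qquad\Lambda_0:=x\cdot\nabla+\tfrac d2,
\]
and, for small $\lambda$,
\[
q(\lambda):=\int W_\lambda^p=c\lambda^{\frac{d-2}2},\qquad
M(\lambda):=\int_{B_1}W_\lambda^2\sim
\begin{cases}\lambda,&d=3,\\ \lambda^2|\log\lambda|,&d=4,\\ \lambda^2,&d=5.\end{cases}
\]

\subsection{Linear estimates and local theory}\label{Sub:Local}
We use the Strichartz estimate (see e.g. \cite[Section 2]{Roy})
\begin{equation}\label{Str}
\|e^{it\langle D\rangle}h\|_{L^p_t(\R;L^{2p}_x)}\lesssim\|h\|_{H^1}.
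\end{equation}
Since $\|f(u)\|_{L^1L^2}=\|u\|^p_{L^pL^{2p}}$, it gives local well-posedness in $\cH$, and the following standard fact. There is an absolute $\delta>0$ such that a solution that stays within distance $\delta$ of a compact set $\mathcal K\subset\cH$ on a bounded interval $J$ extends beyond the endpoints of $J$. Its $L^p(J;L^{2p})$ norm is bounded in terms of $\mathcal K$ and $|J|$.

For $H\in L^1((T,\infty);L^2)$, the solution of $(\partial_{tt}-\Delta+1)z=H$ that vanishes at $t=+\infty$ is
\[
\cA H(t):=\int_t^\infty\frac{\sin((s-t)\langle D\rangle)}{\langle D\rangle}H(s)\,ds .
\]

\subsection{Linearized operator}\label{Sub:Lin}
Let $L_\lambda:=-\Delta-f'(W_\lambda)$. The operator $L_1$ has one negative eigenvalue $-k^2$, with a positive, radial, exponentially decaying eigenfunction $\rho$, $\|\rho\|_2=1$. We have $\langle\rho,\Lambda W\rangle=\langle\rho,\Lambda_0\rho\rangle=0$ and $\langle\Lambda W,\Lambda_0\rho\rangle\ne0$. We recall two facts from \cite{KNS}, restated in \cite[Section 3]{Roy}.

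First, an even function $w$ that is close in $\dot H^1$ to some $W_\ell$ has a unique decomposition
\[
w=W_\lambda+g,\qquad\langle g,(\Lambda_0\rho)_{\ul\lambda}\rangle=0,
\]
with $\lambda/\ell$ close to $1$. The quantities $\log\lambda$ and $\xi_1:=\lambda^{-1}\langle g,\rho_{\ul\lambda}\rangle$ are $C^1$ functions of $w$, with bounded derivatives. Second,
\begin{equation}\label{Coer}
\langle L_\lambda g,g\rangle\ge c\|\nabla g\|_2^2-C\xi_1^2 .
\end{equation}
For a pair $\vec w=(w,w_t)\in\cH$ we also set
\[
\xi_2:=\langle w_t,\rho_{\ul\lambda}\rangle,\qquad b_\pm:=k\xi_1\pm\xi_2,\qquad N^2:=\|\nabla g\|_2^2+\|w\|_2^2+\|w_t\|_2^2 .
\]
Writing $W_\lambda=w-g$ on $B_1$, we find
\begin{equation}\label{MN}
q(\lambda)^2+\lambda^2\lesssim M(\lambda)\lesssim N^2,\qquad\|\vec w-(\chi W_\lambda,0)\|_\cH\lesssim N .
\end{equation}
For even data outside $\cT$, in a fixed neighborhood of $\{(W_\lambda,0)\}$, the functional of Theorem \ref{Thm:Roy} is $\Theta=-\operatorname{sign}\xi_1$ \cite[Section 3]{Roy}.

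\subsection{Functionals}
Let $v$ and $u=v+w$ solve \eqref{KG}. Set
\[
G(v,w):=F(v+w)-F(v)-f(v)w-F(w).
\]
Then $\partial_{tt}w-\Delta w+w=f(w)+\partial_wG$. The \emph{relative energy} and its derivative are
\begin{equation}\label{RelE}
\cE:=E(\vec w)-E_W-\int G(v,w)\,dx,\qquad\dot\cE=-\int\partial_tv\,\partial_vG(v,w)\,dx .
\end{equation}

\section{Proof of Theorem \ref{Thm:Main}}\label{Sec:Main}

The first proposition, proved in Section \ref{Sec:Back}, provides the solution that is positive at the origin.

\begin{prop}\label{Prop:Back}
Let $\alpha\in J_d$. There are an even free wave $v_1\ne0$ with data in $H^3\times H^2$, a continuous radial function $U$ with $U(0)=1$, and $c_0>0$ such that the following holds. Let $\gamma>0$, $v_L:=\gamma v_1$ and $V(t):=c_0\gamma^pt^{-\alpha p}$. There is an even solution $v=v_L+z$ of \eqref{KG} on some $[T_1,\infty)$ such that, with constants depending on $\gamma$,
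\begin{gather}
|v_L|+|\nabla v_L|\lesssim t^{-\alpha},\qquad|\partial_tv_L|\lesssim t^{-\alpha}\min(1,|x|),\label{B1}\\
\|\vec z(t)\|_{H^3\times H^2}+\|\partial_tz\|_{L^p((t,\infty);W^{1,2p})}\lesssim t^{1-\alpha p},\label{B2}\\
\esssup_{|x|\le1}\|\partial_t(\bar v-VU)(\cdot,x)\|_{L^2(T,\infty)}=o\big(T^{-\frac12-\alpha p}\big)\qquad(T\to\infty).\label{B3}
\end{gather}
\end{prop}

We treat two backgrounds $v$ at the same time.

\emph{Case I.} We take $v,V,U$ from Proposition \ref{Prop:Back}, and $T_*:=\infty$.

\emph{Case II.} We take the solution $v$ with $\vec v(0)=(0,-\gamma\chi)$, and $T_*:=0$, $V(t):=\gamma|t|$, $U:=1$. Near $t=0$ we have $\vec v\in C(H^3\times H^2)$, because $\|f(v)\|_{H^2}\lesssim\|v\|_{H^3}^p$. By finite speed of propagation $v(t,x)=y(t)$ on $B_1$ for small $|t|$, where $y''+y=f(y)$, $y(0)=0$ and $y'(0)=-\gamma$.

In both cases, as $t\uparrow T_*$,
\begin{equation}\label{H}
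\eps(t):=\|v\|_\infty+\|\nabla v\|_{L^{2d}(B_1)}\to0,\qquad\sup_{B_1}\Big|\frac{\bar v}V-U\Big|\to0 .
\end{equation}
In Case I, $\eps\lesssim_\gamma t^{-\alpha}$, and the second limit follows by integrating \eqref{B3} over dyadic intervals. In both cases we also have $\|\vec v(t)\|_{H^3\times H^2}\lesssim\gamma$ near $T_*$, and $\|\vec v(t)\|_\cH^2\to2E(\vec v)=c\gamma^2$ with $c>0$.

For an even solution $u=v+w$ we apply the notation of Subsection \ref{Sub:Lin} to $\vec w(t)$, and we set
\[
Q:=q(\lambda)V,\qquad
\lambda_*:=\begin{cases}V^2,&d=3,5,\\ V/|\log V|,&d=4,\end{cases}\qquad
Q_*:=q(\lambda_*)V,\qquad\mu:=\frac Q{Q_*}.
\]
Note that $\lambda_*+q(\lambda_*)\lesssim V$. We say that $u$ is \emph{admissible} at time $t$ if $t$ is close enough to $T_*$ and $N,\lambda\le\delta_0$, where $\delta_0$ is a small constant. We say that it is \emph{confined} if in addition
\[
\cE\le0,\qquad|b_+|\le\sqrt Q,\qquad|b_-|\le\sqrt Q .
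\]
From now on, outside Section \ref{Sec:Back}, constants depend only on $d$ and $\alpha$ unless indicated. The required closeness to $T_*$ may depend on $\gamma$. The symbol $o(1)$ refers to $t\to T_*$, uniformly in $u$.

The next proposition, proved in Section \ref{Sec:Mod}, gives the basic estimates near the bubble.

\begin{prop}\label{Prop:Mod}
If $u$ is admissible, then
\begin{gather}
cN^2\le\cE+2Q+C(b_+^2+b_-^2),\qquad|\cE|\lesssim N^2+Q,\label{En}\\
|\dot\lambda|\lesssim N,\qquad\lambda\dot b_\pm=\pm kb_\pm+O((\eps+N)N).\label{Mod}
\end{gather}
If $u$ is confined, then
\begin{equation}\label{Conf}
N^2+|\cE|\lesssim Q,\qquad\lambda\lesssim\lambda_*,\qquad M(\lambda)\lesssim\mu^{\frac13}Q .
\end{equation}
\end{prop}

The third proposition, proved in Section \ref{Sec:Rep}, says that a positive background repels the bubble from $\lambda=0$.

\begin{prop}\label{Prop:Rep}
Let $u$ be confined on an interval $J$ with $|J|\le1$ and $\max_JV\le2\min_JV$. Then $\int_J\mu\,dt\gtrsim|J|^{19}$.
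\end{prop}

The fourth proposition, proved in Section \ref{Sec:Trap}, is the construction itself.

\begin{prop}\label{Prop:Trap}
Let $T_0$ be close enough to $T_*$ and $\sigma\in\{\pm1\}$. There is an even solution $u$ that is admissible on $[T_0,T_*)$ and satisfies
\[
N^2+b_+^2+b_-^2\lesssim Q,\qquad\lambda\lesssim\lambda_*,\qquad b_-(T_0)=\tfrac\sigma2\sqrt{Q(T_0)} .
\]
In Case I we have $\lambda\sim\lambda_*$.
\end{prop}

The last proposition, proved in Section \ref{Sec:Eject}, follows this solution into the past.

\begin{prop}\label{Prop:Eject}
Let $\delta_1$ be small, let $\gamma$ be small depending on $\delta_1$, and let $T_0$ be close enough to $T_*$. Then the solution of Proposition \ref{Prop:Trap} extends to a time $t_1<T_0$ at which it is admissible and
\[
b_-=\sigma\delta_1,\qquad|b_+|\le\delta_1/2,\qquad N\lesssim\delta_1 .
\]
\end{prop}

We can now prove Theorem \ref{Thm:Main}.

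\emph{Parts $(1)$ and $(2)$.} Choose $\gamma$ so that $E(\vec v)=E_0-E_W$, and let $u$ be given by Proposition \ref{Prop:Trap}. Then $N$, $\lambda$ and $\cE$ tend to $0$ as $t\to T_*$. Expanding the energy,
\[
E(\vec u)=E(\vec v)+E_W+\cE+\int\big(v_tw_t+(-\Delta v+v-f(v))w\big)\,dx .
\]
The integral is $O_\gamma(N)$, so $E(\vec u)=E_0$. In Case I, \eqref{B2} gives $(1)$. In Case II we get $(2)$ with $\vec\phi=\vec v(0)$. Indeed $\lambda\lesssim\lambda_*=o(|t|)$, and $T_+(u)=0$ because $W_{\lambda(t)}$ has no limit in $\dot H^1$.

\emph{Part $(3)$.} Let $E_0-E_W$, and hence $\gamma$, be small. We have
\[
\limsup_{t\to T_*}d_\cS^2(\vec u(t))\le2(E_0-E_W).
\]
By \eqref{T}, $\vec u(t)\in\cT$ near $T_*$. So the future type of $u$ is $\infty$ in Case I and $\mathrm f$ in Case II.

At the time $t_1$ of Proposition \ref{Prop:Eject}, we have $\sigma\xi_1=\sigma(b_++b_-)/(2k)\sim\delta_1$. Passing from $w$ to $u=w+v$ changes $\xi_1$ by $O(\gamma)$. Hence $d_\cS(\vec u(t_1))\sim\delta_1$, while $E_0-E_W\sim\gamma^2\ll\delta_1^2$. It follows that $\vec u(t_1)\notin\cT$ and $\Theta(\vec u(t_1))=-\sigma$. By Theorem \ref{Thm:Roy}, $\vec u(t)\notin\cT$ for all $t\le t_1$, and the past type is $-\sigma$. Time translation and time reversal now give the eight sets.

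Finally, let $u^s$ be the solution with data $(s\chi W_\ell,0)$, $0\le s\le2$. If $\ell$ is small, all these data are in $\cH^\epsilon$. Let $O_\pm$ be the set of $s$ such that $\vec u^s(t)\notin\cT$ and $\Theta(\vec u^s(t))=\pm1$ for some $t$. These sets are open. They are disjoint: $u^s$ is even in time, so $\{t:\vec u^s(t)\in\cT\}$ is a symmetric interval, and its complement in $I(u^s)\cap[0,\infty)$ is connected. The solutions $u^0$ and $u^2$ have energy below $E_W$, so they never meet $\cT$. The first is zero, and the second blows up by \cite{IMN1}. Thus $0\in O_+$ and $2\in O_-$. Some $s\in(0,2)$ therefore lies in neither set, and $\vec u^s$ stays in $\cT$. \qed

\section{Proof of Proposition \ref{Prop:Back}}\label{Sec:Back}

Constants in this section may depend on $\gamma$. Since $\alpha\in J_d$, we have $\alpha(p-1)>1$, $\alpha p+\frac12<p$ and $\frac34<\alpha<1$. Put $\nu_1:=(p-1)(\alpha(p-1)-1)>0$, so that
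\[
t^{(1-\alpha p)(p-1)}=t^{-\alpha(p-1)-\nu_1}.
\]
We have $\nu_1>10$ if $d=3$ and $\nu_1>1$ if $d=4$. So we can fix $0<\nu<\min(\frac12,\nu_1)$ with
\begin{equation}\label{nu}
\nu+\alpha p+\tfrac12<p,\qquad\min\big(1+\alpha,\tfrac{d-1}2\big)+\nu_1-\nu>1+\alpha .
\end{equation}

Write $x=(x',x'')\in\R^2\times\R^{d-2}$ and $\zeta:=x_1+ix_2=|x'|e^{i\theta}$. Let $R_\theta$ be the rotation of angle $\theta$ in the variable $x'$. Let $Y$ be the kernel of $(1-\Delta)^{-1}$; it is positive and decays exponentially.

\subsection{A rotating wave}

\begin{lem}\label{Lem:Rot}
There are $\Omega>\frac12$ and even functions $\psi_2,\psi_4\in C^\infty(S^{d-1})$ with $\psi_m(R_\theta\omega)=e^{im\theta}\psi_m(\omega)$ such that
\begin{gather*}
\Psi(t,x):=\re\sum_{m\in\{2,4\}}e^{im\Omega t}\phi_m(x),\\
\phi_m(x):=\int_{S^{d-1}}e^{i\kappa_m\omega\cdot x}\psi_m(\omega)\,d\omega,\qquad\kappa_m:=\sqrt{m^2\Omega^2-1},
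\end{gather*}
satisfies $\int Y(x)f(\Psi(0,x))\,dx>0$.
\end{lem}

\begin{proof}
Consider
\[
I(s):=\int Yf\big(\re\zeta^2+s\re\zeta^4\cos(\sqrt3x_3)\big)\,dx .
\]
The rotation $R_{\pi/2}$ shows that $I(0)=0$. Next,
\[
I'(0)=p\int_{\R^2}|x'|^{2p+2}|\cos2\theta|^{p-1}\cos4\theta\Big(\int Y(x)\cos(\sqrt3x_3)\,dx''\Big)dx' .
\]
The inner integral is the kernel of $(4-\Delta)^{-1}$ on $\R^2$, which is radial and positive. The angular integral is positive, because $|\cos2\theta|^{p-1}$ is an increasing function of $\cos4\theta$, and $\cos4\theta$ has mean zero. Hence $I(s)>0$ for some $s>0$.

Let $\psi$ be a smooth even probability density on $S^{d-1}$ that is invariant under all $R_\theta$ and vanishes near $\{\omega'=0\}$. Take
\[
\psi_m(\omega):=m!\,\Big(\frac2{i\kappa_m}\Big)^m\frac{(\omega_1+i\omega_2)^m}{|\omega'|^{2m}}\,\psi(\omega).
\]
Let $j_m(r):=2^mm!\,r^{-m}J_m(r)$, where $J_m$ is the Bessel function. Then $|j_m|\le1=j_m(0)$. Integrating in the angle of $\omega'$ gives
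\[
\phi_m(x)=\zeta^m\int j_m(\kappa_m|\omega'||x'|)\cos(\kappa_m\omega''\cdot x'')\,\psi(\omega)\,d\omega .
\]
Let $\Omega\downarrow\frac12$, so that $\kappa_2\to0$ and $\kappa_4\to\sqrt3$, and let $\psi$ concentrate at $\pm(0,0,1,0,\dots)$. Then $\phi_2\to\zeta^2$ and $\phi_4\to\zeta^4\cos(\sqrt3x_3)$ pointwise, with $|\phi_m|\le|\zeta|^m$. Multiply $\psi_4$ by $s$ and use dominated convergence.
\end{proof}

We multiply $\psi_2$ and $\psi_4$ by $\gamma$. By stationary phase, $\Psi$ and its derivatives are $O(X^{-\frac{d-1}2})$. Since $\Psi(t,x)=\Psi(0,R_{\Omega t}x)$, the spherical mean $S:=\overline{f(\Psi)}$ does not depend on $t$. Let $U_0:=Y*S$. Then $|S|+|U_0|\lesssim X^{-\frac{d+2}2}$, and $U_0(0)=c_0\gamma^p$ with $c_0>0$. We set $U:=U_0/U_0(0)$, so that $VU=t^{-\alpha p}U_0$.

\subsection{The free wave}
Let $a\in C^\infty(\R)$ be nonnegative, vanish for $t\le0$, and equal $t^{-\alpha}$ for $t\ge1$. Let $\chi_0\in C_c^\infty(\R)$ satisfy $\chi_0(0)=1$, with $2\Omega+\tau>1$ on its support. Define
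\begin{gather*}
\Gamma_m(t,x):=\frac1{2\pi}\int e^{i\tau t}\chi_0(\tau)\,\phi_m\Big(\frac{\sqrt{(m\Omega+\tau)^2-1}}{\kappa_m}\,x\Big)d\tau,\\
v_L:=\re\sum_{m\in\{2,4\}}e^{im\Omega t}(a*_t\Gamma_m),\qquad Z:=\partial_t-\Omega\partial_\theta .
\end{gather*}
The function $e^{im\Omega t}\Gamma_m$ is a free wave whose spatial Fourier transform lies in $C_c^\infty(\R^d\setminus\{0\})$. The convolution multiplies this Fourier transform by $\hat a(\langle\xi\rangle-m\Omega)$, and $a\in L^2$. So $v_L$ is a non-zero even free wave with data in every Sobolev space. We have $v_L(t,0)=0$ and $\bar v_L=0$. Since $\partial_\theta\Gamma_m=im\Gamma_m$, the function $Zv_L$ is given by the same formula as $v_L$, with $a'$ in place of $a$.

Let $\partial$ denote any space-time derivative, of any order including zero, and fix a large $n$. The group velocities of $e^{im\Omega t}\Gamma_m$ lie in a compact subset of $(0,1)$. The dispersive estimate, and non-stationary phase where $|t|\gg X$ or $|t|\ll X$, give
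\[
|\partial\Gamma_m|\lesssim X^{-\frac d2}(1+|t|/X)^{-n}.
\]
Splitting the convolution at $t/2$, we obtain for $t\ge2$
\begin{equation}\label{L1}
|\partial v_L|\lesssim e_0,\qquad|\partial Zv_L|\lesssim e_1+e_2,
\end{equation}
where
\[
e_0:=t^{-\alpha}X^{1-\frac d2},\qquad e_1:=t^{-1}e_0,\qquad e_2:=X^{-\frac d2}(1+t/X)^{-n}.
\]
This proves \eqref{B1}. Note that $e_0^{p-1}=t^{-\alpha(p-1)}X^{-2}$ and $\|e_0\|_{2p}\lesssim t^{-\alpha}$.

For fixed $x$, convolution in time with $\partial\Gamma_m(\cdot,x)$ has norm $O(X^{-\frac d2})$ from $L^1$ to $L^\infty$. By Plancherel it has norm $O(X^{-\frac{d-1}2})$ on $L^2$. Let $r=2(p-1)$. Then $a\in L^{r'}$, because $\alpha>1-\frac1r$. Interpolation gives
\begin{equation}\label{L2}
\big\||\partial v_L(\cdot,x)|^{p-1}\big\|_{L^2_t}\lesssim X^{\frac12-\frac{d(p-1)}2}.
\end{equation}
Finally, $\Gamma_m(\cdot,x)$ is a Schwartz function with integral $\phi_m(x)$. Hence, locally uniformly in $x$ and for $j\in\{0,1\}$,
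\begin{equation}\label{L3}
t^\alpha\partial_t^jv_L-\partial_t^j\Psi\to0,\qquad t^{1+\alpha}\partial_t^jZv_L+\alpha\partial_t^j\Psi\to0\qquad(t\to\infty).
\end{equation}

\subsection{The nonlinear correction}
Consider the even functions $z$ on $[T_1,\infty)$ with $\|z(t)\|_{H^3}\le t^{-\alpha}$, and put $v=v_L+z$. Since $H^3\subset W^{1,2p}\cap L^\infty$, we get from \eqref{L1}
\[
\|f(v)\|_{H^2}\lesssim\|v\|_{W^{1,2p}}^p+\|v\|_{2p}^{p-1}\|\nabla^2v_L\|_{2p}+\|v\|_\infty^{p-1}\|\nabla^2z\|_2\lesssim t^{-\alpha p}.
\]
Also $\|f'(v)\|_\infty\lesssim t^{-\alpha(p-1)}$, which is integrable. So for large $T_1$ the map $z\mapsto\cA f(v_L+z)$ preserves this set, and it is a contraction for the norm $\sup_tt^\alpha\|z(t)\|_2$. Its fixed point gives the solution $v$. The energy estimate and \eqref{Str} give \eqref{B2}, together with $\|z\|_{L^p((t,\infty);W^{2,2p})}\lesssim t^{1-\alpha p}$.

Put $e_z:=|z|+|\partial_tz|$ and $\mathfrak z(t):=\|z\|_\infty+\|e_z\|_{d(p-1)}$. Both $H^2$ and $W^{1,2p}$ embed into $L^{d(p-1)}$, and $2(p-1)\ge p$. Therefore
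\begin{equation}\label{Z1}
\|e_z^{p-1}(t)\|_2+\|\mathfrak z^{p-1}\|_{L^2(t,\infty)}\lesssim t^{-\alpha(p-1)-\nu_1}.
\end{equation}

We claim that
\begin{equation}\label{Z2}
Zz=\cA(f'(v)Zv),\qquad\|Zz(t)\|_{H^1}+\|\partial_tZz(t)\|_2\lesssim t^{-\alpha p}.
\end{equation}
We have $\|e_0^{p-1}e_1\|_2\lesssim t^{-1-\alpha p}$ and $\|e_0^{p-1}e_2\|_2\lesssim t^{-\alpha(p-1)-2}$. Moreover $\|e_1+e_2\|_\infty\lesssim t^{-\min(1+\alpha,d/2)}$. With \eqref{Z1} and \eqref{nu} this gives
\[
\||v|^{p-1}(e_1+e_2)\|_2\lesssim t^{-1-\alpha p}.
\]
For $0<h\le1$ let $D_hz(t,x):=h^{-1}(z(t+h,R_{-\Omega h}x)-z(t,x))$. Then $D_hz=\cA D_hf(v)$ and $|D_hv_L|\lesssim e_1+e_2$. The finite quantity $m_h(T):=\sup_{t\ge T}\|D_h\vec z(t)\|_\cH$ thus satisfies
\[
m_h(T)\lesssim T^{-\alpha p}+T^{1-\alpha(p-1)}m_h(T).
\]
After increasing $T_1$ we get $m_h(T)\lesssim T^{-\alpha p}$. Letting $h\to0$ proves \eqref{Z2}.

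\subsection{The solution near the origin}
We need an estimate in reversed space-time norms, of the kind introduced in \cite{BG}; see \cite{BC} for the Klein-Gordon equation. Let $\Sigma_T:=\{t\ge T-1,\ |x|\le t+2\}$ and
\[
\|H\|_{\mathcal Y_T}:=\big\|X^{\frac12+\nu}(|H|+|\partial_tH|)\big\|_{L^2(\Sigma_T)}+\|H\|_{L^2((T-1,\infty);L^3(B_2))}.
\]

\begin{lem}\label{Lem:Rev}
If $T\ge2$ and $H\in L^1((T-1,\infty);L^2)$, then
\[
\esssup_{|x|\le1}\|\cA H(\cdot,x)\|_{L^2(T,\infty)}\lesssim\|H\|_{\mathcal Y_T}.
\]
\end{lem}

\begin{proof}
By finite speed of propagation we may multiply $H$ by a smooth cut-off that is supported in $\Sigma_T$, has bounded derivatives, and equals $1$ on $\{t\ge T,\ |x|\le t+1\}$. By Fatou's lemma we may also assume that $H$ has compact support in time.

For $\delta>0$, the Fourier transform in time of $e^{\delta t}\cA H$ is obtained from that of $e^{\delta t}H$ by applying $(\kappa^2-\Delta)^{-1}$, where $\kappa^2=1-(\tau+i\delta)^2$ and $\re\kappa>0$. The kernel of this operator is $c(\kappa/|x|)^{\frac{d-2}2}K_{\frac{d-2}2}(\kappa|x|)$, with $K$ the modified Bessel function. It is bounded by
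\[
C\big(|x|^{2-d}+|\kappa|^{\frac{d-3}2}|x|^{-\frac{d-1}2}\big),
\]
and $\frac{d-3}2\le1$. Use Minkowski's inequality and Plancherel's theorem, and let $\delta\to0$. This gives
\[
\|\cA H(\cdot,x)\|_{L^2_t}\lesssim\int|x-y|^{2-d}\|H(\cdot,y)\|_{L^2_t}+|x-y|^{-\frac{d-1}2}\|H(\cdot,y)\|_{H^1_t}\,dy .
\]
On $B_2$ the two weights belong to $L^{3/2}$ and $L^2$ respectively. Outside $B_2$ both are $O(\langle y\rangle^{-\frac{d-1}2})$, and $\langle y\rangle^{-\frac d2-\nu}\in L^2$. H\"older's and Minkowski's inequalities finish the proof.
\end{proof}

Since $\bar v_L=0$ and $\partial_\theta z$ has zero spherical mean, $\partial_t\bar v=\overline{Zz}$. Also $(a^p)'U_0=\cA((a^p)'S+(a^p)'''U_0)$. By \eqref{Z2},
\[
\partial_t(\bar v-VU)=\cA\big(\bar H_1+\bar H_2-(a^p)'''U_0\big),
\]
where
\[
H_1:=f'(v)Zz,\qquad H_2:=f'(v)Zv_L-(a^p)'f(\Psi).
\]
Spherical averaging does not increase the $\mathcal Y_T$ norm, up to a constant, and $\|(a^p)'''U_0\|_{\mathcal Y_T}\lesssim T^{-\frac52-\alpha p}$. So \eqref{B3} follows once we prove
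\begin{equation}\label{H12}
\|H_1\|_{\mathcal Y_T}+\|H_2\|_{\mathcal Y_T}=o\big(T^{-\frac12-\alpha p}\big).
\end{equation}

For $H_1$ we have
\[
|H_1|+|\partial_tH_1|\lesssim(e_0^{p-1}+|z|^{p-1})|\partial_tZz|+(e_0^{p-1}+e_z^{p-1})|Zz| .
\]
Use \eqref{Z2}, the embedding $H^1\subset L^{2^*}\cap L^3$, and $X\lesssim t$ on $\Sigma_T$. The spatial norms at time $t$ are then $O\big(t^{-\alpha p}(t^{-\alpha(p-1)}+t^{\frac12+\nu}\mathfrak z^{p-1})\big)$. By \eqref{Z1},
\[
\|H_1\|_{\mathcal Y_T}\lesssim T^{\frac12-\alpha p-\alpha(p-1)}=o\big(T^{-\frac12-\alpha p}\big).
\]

For $H_2$, fix $R\ge2$. By \eqref{B2}, $t^\alpha\vec z\to0$ in $H^3\times H^2$. The functions $f'$ and $f''$ are continuous and homogeneous. Hence \eqref{L3} shows that $t^{1+\alpha p}H_2\to0$ in $L^\infty(B_R)$ and $t^{1+\alpha p}\partial_tH_2\to0$ in $L^2(B_R)$. So the region $B_R$ contributes $o(T^{-\frac12-\alpha p})$. Outside $B_R$ we use
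\[
|H_2|+|\partial_tH_2|\lesssim t^{-1-\alpha p}X^{-\frac{d+2}2}+(|v_L|+|\partial_tv_L|)^{p-1}e_2+e_z^{p-1}(e_1+e_2).
\]
The first term contributes $O(R^{\nu-\frac12}T^{-\frac12-\alpha p})$. By \eqref{L2} and $\frac{d(p-1)}2=p+1$, the second contributes at most
\[
C\big\|X^{1+\nu-\frac{dp}2}(1+T/X)^{-n}\big\|_2\lesssim T^{\nu-p}=o\big(T^{-\frac12-\alpha p}\big),
\]
where we used \eqref{nu}. On $\Sigma_T$ we have $X^{\frac12+\nu}(e_1+e_2)\lesssim t^{\nu-\min(1+\alpha,\frac{d-1}2)}$. So by \eqref{Z1} and \eqref{nu}, the weighted $L^2_x$ norm of the third term is $o(t^{-1-\alpha p})$. Letting $T\to\infty$ and then $R\to\infty$ gives \eqref{H12}. \qed

\section{Proof of Proposition \ref{Prop:Mod}}\label{Sec:Mod}

We write $q=q(\lambda)$, $M=M(\lambda)$ and $\beta:=\min(1,p-2)$. Distinguishing $|w|\le|v|$ from $|v|\le|w|$, we see that
\[
\partial_vG-f(w)=f(v+w)-f(v)-f'(v)w-f(w)
\]
is $O(|v|^{p-2}w^2)$ if $d\in\{4,5\}$, and $O(|v|^3w^2+|v|w^4)$ if $d=3$. Since $G(0,w)=0$, it follows that
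\begin{equation}\label{GD}
|\partial_vG-W_\lambda^p|\lesssim\cD,\qquad|G-vW_\lambda^p|\lesssim|v|\,\cD,
\end{equation}
where
\[
\cD:=W_\lambda^{p-1}|g|+|g|^p+\eps^\beta\big(w^2+\mathbf 1_{d=3}\,w^4\big).
\]

\begin{lem}\label{Lem:D}
If $u$ is admissible and $2d\le r\le\infty$, then
\begin{gather}
\|\cD\|_{r'}\lesssim\lambda^{-\frac dr}(qN+\eps^\beta N^2)+N^p,\label{D1}\\
\|\cD\|_1+\|\min(1,|x|)^{\frac12}\cD\|_{(2d)'}\lesssim N^2,\label{D2}\\
\|\min(1,|x|)\cD\|_1\lesssim(\lambda^{\frac14}+\eps^\beta+N^{p-2})N^2 .\label{D3}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{MN} and the Sobolev inequality,
\[
\|w\|_{L^s(|x|>1)}+\|g\|_{L^s(B_1)}\lesssim N\qquad(2\le s\le2^*).
\]
Hence $\|g\|_s\lesssim N$ for $p\le s\le2^*$. As $pr'$, $2r'$ and, for $d=3$, $4r'$ are at most $2^*$, this controls $|g|^p$. It also lets us replace $w$ by $W_\lambda\mathbf 1_{B_1}$ in the last term of $\cD$.

Let $\phi$ be $W_\lambda^2\mathbf 1_{B_1}$ or, if $d=3$, $W_\lambda^4\mathbf 1_{B_1}$. Then $\|\phi\|_1\lesssim M$ and $\|\phi\|_\infty\lesssim\lambda^{-d}M$. Also $|x|^d\phi\lesssim M$, since $\phi$ is radial and nonincreasing. Therefore $\|\phi\|_{r'}\lesssim\lambda^{-d/r}M$ and $\||x|^{d/r}\phi\|_{r'}\lesssim M$.

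Finally $W^{p-1}\sim X^{-4}$. H\"older's inequality and scaling give
\[
\||x|^jW_\lambda^{p-1}g\|_{r'}\lesssim\lambda^{j-\frac dr}qN\qquad\text{if }\ 0\le j<4-\tfrac{d+2}2+\tfrac dr .
\]
We use this with $j=0$, with $(j,r)=(\frac12,2d)$, and with $(j,r)=(\frac14,\infty)$. The lemma follows from $q^2\lesssim M\lesssim N^2$.
\end{proof}

Expand $E_{wa}$ around $(W_\lambda,0)$, and use \eqref{GD}, \eqref{D2} and $\int_{|x|>1}W_\lambda^p\lesssim q\lambda^2\lesssim N^2$. We get
\begin{equation}\label{Exp}
\cE=\tfrac12\big(\|w\|_2^2+\|w_t\|_2^2+\langle L_\lambda g,g\rangle\big)-\int_{B_1}\bar v\,W_\lambda^p+O((\eps+N)N^2).
\end{equation}
By \eqref{H}, the ratio of the last integral to $Q$ tends to $1$ as $t\to T_*$ and $\lambda\to0$. Now \eqref{Coer} gives \eqref{En}.

If $u$ is confined, \eqref{En} yields $M\lesssim N^2\lesssim Q$ and $|\cE|\lesssim Q$. The ratio $M/Q$ is comparable to $\mu$ if $d=3$, to $\mu|\log\lambda|/|\log V|$ if $d=4$, and to $\mu^{1/3}$ if $d=5$. Its boundedness gives $\lambda\lesssim\lambda_*$, that is $\mu\lesssim1$. For $d=4$ we then have $M/Q\lesssim\mu(1+|\log\mu|)$. This proves \eqref{Conf}.

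It remains to prove \eqref{Mod}. We have $\partial_tg=w_t+\dot\lambda(\Lambda W)_{\ul\lambda}$. Differentiating the orthogonality condition gives $|\dot\lambda|\lesssim N$. Since $\langle\Lambda W,\rho\rangle=0$, we get $\lambda\dot\xi_1=\xi_2+O(N^2)$. Next,
\[
w_{tt}=-L_\lambda g+\big[f(W_\lambda+g)-f(W_\lambda)-f'(W_\lambda)g\big]-w+\partial_wG .
\]
Pair this with $\lambda\rho_{\ul\lambda}$. The first term gives $k^2\xi_1$. The bracket is $O(N^2)$ in $L^{(2^*)'}$, so it gives $O(N^2)$. The mass term gives $O(\lambda N)=O(N^2)$. Since $|\partial_wG|\lesssim\eps(|w|^{p-1}+|w|)$ and $\|w\|_{2^*}\lesssim1$, the last term gives $O(\eps(q+\lambda N))=O(\eps N)$. Hence $\lambda\dot\xi_2=k^2\xi_1+O((\eps+N)N)$, and \eqref{Mod} follows. \qed

\section{Proof of Proposition \ref{Prop:Rep}}\label{Sec:Rep}

On $J$ the function $Q_*$ is comparable to a constant. For a subinterval $J'$ we write $\bar\mu(J'):=\sup_{J'}\mu$.

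\subsection{A bound on the supremum}
We claim that
\begin{equation}\label{Sup}
\bar\mu(J')^3\lesssim\frac1{|J'|}\int_{J'}\mu\,dt .
\end{equation}
We first show that $\|w\|_2^2\gtrsim\mu^3Q_*$. For any $R$, \eqref{Conf} gives
\[
\|w\|_2\ge\|W_\lambda\|_{L^2(B_R)}-CR\sqrt{\mu Q_*} .
\]
If $d=5$, take $R=\lambda$. The square of the first term is $\sim\lambda^2\sim\mu^{4/3}Q_*$, and the second term is negligible. If $d\in\{3,4\}$, take $R=c\mu$ with $c$ small. The square of the first term is $\sim\lambda R\sim c\mu^3Q_*$ for $d=3$, and $\sim\lambda^2\log(R/\lambda)\gtrsim\mu^2Q_*$ for $d=4$. The square of the second is $O(c^2\mu^3Q_*)$. The lower bound follows.

On the other hand, $\|w\|_2^2$ and its time derivative are both $O(N^2)=O(\mu Q_*)$. The supremum of $\|w\|_2^2$ on $J'$ is at most its average plus its total variation. This proves \eqref{Sup}.

\subsection{Virial identity}
Let $J'=[t',t'']$ and $\bar\mu=\bar\mu(J')$. We claim that if $\bar\mu$ is below a small constant $\mu_0$, then
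\begin{equation}\label{Vir}
\int_{J'}\mu\,dt\lesssim\bar\mu^{\frac16}\big(\mu(t')+\mu(t'')\big).
\end{equation}
Let $\delta>0$ be small, $K:=e^{1/\delta}$ and $R:=\bar\mu^{1/3}$. We assume $KR\le1$. Choose a smooth radial $\eta$ with $0\le\eta\le1$, equal to $1$ on $B_R$, supported in $B_{KR}$, and such that $|x||\nabla\eta|\lesssim\delta$. Set
\[
P:=\int\eta\,w_t\,\Lambda w\,dx .
\]
By Hardy's inequality and \eqref{Conf},
\begin{equation}\label{Pb}
|P|\lesssim N(M^{\frac12}+KRN)\lesssim_\delta\bar\mu^{\frac16}Q .
\end{equation}
Integrate by parts, and use $v\partial_vG+w\partial_wG=2^*G$. This gives
\begin{align*}
\dot P={}&-\int\eta w_t^2+\int\eta w^2\\
&+\int(x\cdot\nabla\eta)\Big(\frac{|\nabla w|^2+w^2-w_t^2}2-F(w)\Big)-\int\Lambda w\,\nabla\eta\cdot\nabla w\\
&-\int(x\cdot\nabla\eta)G-\int\eta\,\Lambda v\,\partial_vG .
\end{align*}
The first line is at most $C(M+K^2R^2N^2)\lesssim(\bar\mu^{1/3}+K^2R^2)Q$.

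The integrands of the second line are supported in $|x|\ge R$. By the Hardy and Sobolev inequalities this line is $O(\delta(N^2+q^2R^{2-d}))$. This is $O(\delta Q)$, because $q\lesssim\mu V$ and $R^{d-2}\ge\bar\mu$.

In the third line we replace $G$ by $vW_\lambda^p$ and $\partial_vG$ by $W_\lambda^p$. By \eqref{GD} and \eqref{D2} the error is $O(\eps N^2)=o(Q)$. After one more integration by parts, the main term is
\[
\int\eta\,\bar v\,\Big(x\cdot\nabla+\frac{d+2}2\Big)W_\lambda^p\,dx=-\Big(\frac{d-2}2+o(1)\Big)Q .
\]
Here we used \eqref{H}, and $\lambda\lesssim\lambda_*\mu^{2/3}=o(R)$.

Choose $\delta$ small and then $\mu_0$ small. We obtain $\dot P\le-Q/4$ on $J'$. Together with \eqref{Pb} this proves \eqref{Vir}.

\subsection{Conclusion}
If $\bar\mu(J)\ge\mu_0$, the proposition follows from \eqref{Sup}. Otherwise let $t_0$ be the midpoint of $J$, and set $j(s):=\int_{t_0-s}^{t_0+s}\mu\,dt>0$ for $0<s\le|J|/2$. By \eqref{Vir} and \eqref{Sup},
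\[
j(s)\lesssim\big(j(s)/s\big)^{\frac1{18}}j'(s).
\]
Thus $(j^{1/18})'\gtrsim s^{1/18}$, and $j(s)\gtrsim s^{19}$. \qed

\section{Proof of Proposition \ref{Prop:Trap}}\label{Sec:Trap}

Let $T_n\uparrow T_*$, with $T_n>T_0$. We solve backward from $T_n$ and then let $n\to\infty$. We write $\beta_\pm:=b_\pm/\sqrt Q$.

\subsection{The data}
Let $\ell:=\ell_0\lambda_*(T_n)$, where $\ell_0$ is a small constant, and let $Q_0:=q(\ell)V(T_n)$. For $|s|\le2$ we prescribe
\[
\vec w(T_n):=(\chi W_\ell,0)+\frac{s\sqrt{Q_0}}{2}\Big(\frac\ell k\,\rho_{\ul\ell},\,-\rho_{\ul\ell}\Big).
\]
The function $(\chi-1)W_\ell$ has $\dot H^1$ norm $O(q(\ell))$. Its inner products with $\rho_{\ul\ell}$ and $(\Lambda_0\rho)_{\ul\ell}$ are exponentially small in $1/\ell$. Hence $\lambda=\ell(1+o(1))$, $\beta_+=o(1)$ and $\beta_-=s+o(1)$.

The terms in $\rho$ contribute $\frac12(\xi_2^2-k^2\xi_1^2)+o(Q_0)=o(Q_0)$ to \eqref{Exp}. Therefore
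\[
\cE(T_n)\le CM(\ell)-(1+o(1))Q_0\le-Q_0/2,
\]
provided that $\ell_0$ is small. We fix such an $\ell_0$, so that $Q_0\sim Q_*(T_n)$. We restrict $s$ to an interval $[s_-,s_+]$ on which $|\beta_-(T_n)|\le1$, and such that $\beta_-(T_n)=\pm1$ at $s=s_\pm$.

Let $\vartheta>0$ be a small constant, to be fixed below. Let $t_*=t_*(s)$ be the infimum of the times $t\in[T_0,T_n]$ such that, on $[t,T_n]$, the solution exists, is confined, and satisfies
\begin{equation}\label{Boot}
-\cE\ge\vartheta Q_*\quad\text{(Case I)},\qquad-\cE\ge Q_0/4\quad\text{(Case II)}.
\end{equation}
By \eqref{Conf}, $N$ and $\lambda$ are $o(1)$ on this interval, and $\lambda$ is bounded below. By \eqref{MN} and Subsection \ref{Sub:Local}, the solution extends past $t_*$.

\subsection{Improvement of \eqref{Boot} in Case I}
Here \eqref{Boot} and \eqref{Conf} give $\vartheta\lesssim\mu\lesssim1$. By \eqref{RelE}, \eqref{GD} and $\dot V=-\alpha pV/t$,
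\[
\dot\cE=(\alpha p+o(1))\frac Qt+O(\mathcal R_1+\mathcal R_2+\mathcal R_3+\mathcal R_4),
\]
where
\begin{align*}
\mathcal R_1&:=\int_{B_1}W_\lambda^p|\partial_t(\bar v-VU)|,&\mathcal R_2&:=\int_{|x|>1}W_\lambda^p|\partial_tv|,\\
\mathcal R_3&:=\int|\partial_tv_L|\,\cD,&\mathcal R_4&:=\int|\partial_tz|\,\cD .
\end{align*}
We show that each $\mathcal R_i$ has integral $o(Q_*(T))$ over $[T,2T]\cap[t_*,T_n]$, as $T\to\infty$. In these four estimates the constants may depend on $\vartheta$ and $\gamma$.

For $\mathcal R_1$, we have $W_{\lambda(t)}\lesssim W_{\lambda_*(T)}$ on this interval. The claim follows from \eqref{B3} and the Cauchy-Schwarz inequality in time.

For $\mathcal R_2$, we have $\mathcal R_2\lesssim q\lambda^2\lesssim QV=o(Q_*/t)$.

For $\mathcal R_3$, we use \eqref{B1}, \eqref{D3} and $\lambda+N\lesssim V$. They give
\[
\mathcal R_3\lesssim t^{-\alpha}(t^{-\alpha p/4}+t^{-\alpha\beta})Q_*=o(Q_*/t),
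\]
since $\alpha(1+\beta)>1$ and $p/4>\frac13$, $\alpha>\frac34$.

For $\mathcal R_4$, let $r=\infty$ if $d\in\{3,4\}$ and $r=70$ if $d=5$, so that $W^{1,2p}\subset L^r$. Then $\|\cD\|_{r'}\lesssim N^2$ by \eqref{D1}. Indeed, for $d=5$ we have $q\lesssim\lambda^{1/2}N$ and $\lambda^{-1/14}\lesssim t^{\alpha/3}$, while $\eps^\beta\lesssim t^{-\alpha/3}$. By \eqref{B2},
\[
\int_T^{2T}\|\partial_tz\|_r\,dt\lesssim T^{2-\frac1p-\alpha p}=o(1).
\]
This proves the claim for $\mathcal R_4$.

Since $Q_*$ decays like a power of $t$, we can sum over dyadic intervals. We get, for $t\in[t_*,T_n]$,
\[
-\cE(t)\ge\frac{Q_0}2+\int_t^{T_n}\frac{Q(t')}{t'}\,dt'-o(Q_*(t)).
\]
If $T_n\le2t$, then $Q_0\gtrsim Q_*(t)$. If $T_n>2t$, we apply Proposition \ref{Prop:Rep} to the unit intervals in $[t,2t]$, and the integral is $\gtrsim Q_*(t)$. In both situations $-\cE(t)\ge(c_1-o(1))Q_*(t)$, where $c_1>0$ does not depend on $\vartheta$. We fix $\vartheta:=c_1/2$ and then take $T_0$ large. The inequality \eqref{Boot} is then strict on $[t_*,T_n]$.

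\subsection{Improvement of \eqref{Boot} in Case II}
On $B_1$ we have $\partial_tv=-\gamma+o(1)$, and $\partial_tv$ is bounded in $L^2\cap L^{2d}$. By \eqref{RelE}, \eqref{GD} and \eqref{D2},
\[
\dot\cE=(\gamma+o(1))q+O_\gamma(q\lambda^2+N^2)\ge\gamma q/2,
\]
because $N^2\lesssim qV$. Hence $-\cE\ge Q_0/2$, and \eqref{Boot} is strict. If $T_n\ge t/2$, Proposition \ref{Prop:Rep} on $[t,t/2]$ gives moreover
\begin{equation}\label{LowII}
Q(t)\gtrsim-\cE(t)\gtrsim\gamma\,q(\lambda_*(t))\,|t|^{19}.
\end{equation}

\subsection{The hyperbolic modes}
On $[t_*,T_n]$ we have $\lambda\dot Q/Q=\frac{d-2}2\dot\lambda+\lambda\dot V/V=o(1)$. In Case II this uses $\lambda_*=o(|t|)$. By \eqref{Mod} and \eqref{Conf},
\[
\lambda\dot\beta_\pm=\pm k\beta_\pm+o(1).
\]
So $\frac d{dt}\beta_+^2>0$ whenever $|\beta_+|\ge\frac12$, and therefore $|\beta_+|\le\frac12$ on $[t_*,T_n]$. It follows that either $t_*=T_0$ or $|\beta_-(t_*)|=1$.

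When $|\beta_-|=1$ we have $\frac d{dt}\beta_-^2<0$. Thus, backward in time, the solution leaves the region $|\beta_-|\le1$ transversally as soon as it reaches its boundary. By continuous dependence on the data, $t_*(s)$ and $\Phi(s):=\beta_-(t_*(s))$ are continuous in $s$. Also $\Phi(s_\pm)=\pm1$. Choose $s$ with $\Phi(s)=\sigma/2$. Then $t_*(s)=T_0$. We call this solution $u_n$.

\subsection{Passage to the limit}
Let $J\subset[T_0,T_*)$ be a compact interval. By \eqref{Boot} in Case I and \eqref{LowII} in Case II, $\lambda_n$ is bounded below on $J$, uniformly for large $n$. By Subsection \ref{Sub:Local}, $\vec u_n$ is bounded in $L^\infty(J;\cH)$ and $u_n$ is bounded in $L^p(J;L^{2p})$. The functions $\lambda_n$ are uniformly Lipschitz.

Along a subsequence, $\lambda_n\to\lambda$ locally uniformly, $u_n\to u$ in $C(J;L^2_{loc})$ for every $J$, and $\vec u_n(t)\rightharpoonup\vec u(t)$ in $\cH$ for every $t$. Since $p<2^*$, we have $f(u_n)\to f(u)$ in $L^1_{loc}$. So $u$ solves \eqref{KG} in the sense of distributions, with $f(u)\in L^1(J;L^2)$. Hence it is a solution in our sense.

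The orthogonality condition and the quantities $b_\pm$ and $Q$ pass to the limit, and $N\le\liminf N_n$. Therefore $u$ has all the stated properties. \qed

\section{Proof of Proposition \ref{Prop:Eject}}\label{Sec:Eject}

We first bound $\dot\cE$ at admissible times. Since $W_\lambda^p=-\Delta W_\lambda$,
\[
\Big|\int W_\lambda^p\,\partial_tv\Big|\le\Big|\int W_\lambda\,\Delta(\chi\partial_tv)\Big|+\int|1-\chi|W_\lambda^p|\partial_tv|\lesssim\gamma M^{\frac12}.
\]
By \eqref{D1} with $r=2d$, we also have $\int|\partial_tv|\,\cD\lesssim\gamma\lambda^{-1/2}N^2$. With \eqref{RelE}, \eqref{GD} and \eqref{MN} this gives
\begin{equation}\label{Edot}
\lambda|\dot\cE|\lesssim\gamma N^2 .
\end{equation}

At time $T_0$ we have $N^2+b_+^2+Q+|\cE|\lesssim b_-^2$. Let $\lambda_0:=\lambda(T_0)$. Let $\tau_0:=1$ in Case I and $\tau_0:=|T_0|$ in Case II, and let $C_1$ be a large constant. Consider the maximal interval $[t_1,T_0]$ on which
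\[
N\le C_1|b_-|,\qquad|b_-|\le\delta_1,\qquad\tfrac12\le\lambda/\lambda_0\le2,\qquad T_0-t\le\tau_0 .
\]
By Subsection \ref{Sub:Local} the solution exists slightly beyond $t_1$. We take $\delta_1$ and $\gamma$ small depending on $C_1$, and we recall that $\eps\lesssim\gamma$.

By \eqref{Mod}, $b_-$ keeps the sign $\sigma$ on $[t_1,T_0]$, and $-\lambda\frac d{dt}|b_-|\ge\frac k2|b_-|$. Hence
\begin{equation}\label{Int}
\int_t^{T_0}|b_-|^j\,\frac{dt'}\lambda\lesssim|b_-(t)|^j\qquad(j=1,2).
\end{equation}
In particular $|\log(\lambda/\lambda_0)|\lesssim C_1\delta_1$. The exponential growth of $|b_-|$ also gives
\[
T_0-t\lesssim\lambda_0|\log Q(T_0)|\lesssim\lambda_0|\log\lambda_0|\lesssim V(T_0),
\]
because $\lambda_0\lesssim\lambda_*(T_0)$. So $T_0-t\le\tau_0/2$, and $Q(t)\lesssim Q(T_0)\lesssim b_-(t)^2$.

Next, \eqref{Mod}, \eqref{Edot} and \eqref{Int} give
\[
|b_+(t)|\le|b_+(T_0)|+CC_1(\gamma+C_1\delta_1)|b_-(t)|,\qquad|\cE(t)|\lesssim(1+\gamma C_1^2)\,b_-(t)^2 .
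\]
Inserting these bounds in \eqref{En}, we obtain $N\le C|b_-|$ with $C$ independent of $C_1$. Take $C_1>C$. Then the only condition that can be saturated at $t_1$ is $|b_-|\le\delta_1$, so $b_-(t_1)=\sigma\delta_1$. Since $b_+(T_0)=o(1)$, we also have $|b_+(t_1)|\le\delta_1/2$. \qed

\begin{thebibliography}{99}

\bibitem{BC} M. Beceanu and G. Chen, \emph{Strichartz estimates for the Klein--Gordon equation in $\R^{3+1}$}, arXiv:2108.06390.

\bibitem{BG} M. Beceanu and M. Goldberg, \emph{Strichartz estimates and maximal operators for the wave equation in $\R^3$}, J. Funct. Anal. 266 (2014), 1476--1510.

\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation}, arXiv:2611.17243.

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011), 273--302.

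\bibitem{DK} R. Donninger and J. Krieger, \emph{Nonscattering solutions and blowup at infinity for the critical wave equation}, Math. Ann. 357 (2013), 89--163.

\bibitem{IMN1} S. Ibrahim, N. Masmoudi and K. Nakanishi, \emph{Scattering threshold for the focusing nonlinear Klein-Gordon equation}, Anal. PDE 4 (2011), 405--460; correction, Anal. PDE 9 (2016), 503--514.

\bibitem{IMN2} S. Ibrahim, N. Masmoudi and K. Nakanishi, \emph{Threshold solutions in the case of mass-shift for the critical Klein-Gordon equation}, Trans. Amer. Math. Soc. 366 (2014), 5653--5669.

\bibitem{J1} J. Jendrej, \emph{Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5}, J. Funct. Anal. 272 (2017), 866--917.

\bibitem{J2} J. Jendrej, \emph{Bounds on the speed of type II blow-up for the energy critical wave equation in the radial case}, arXiv:1509.03331.

\bibitem{KNS} J. Krieger, K. Nakanishi and W. Schlag, \emph{Global dynamics of the nonradial energy-critical wave equation above the ground state energy}, Discrete Contin. Dyn. Syst. 33 (2013), 2423--2450.

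\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation}, Duke Math. J. 147 (2009), 1--53.

\bibitem{Merle} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.

\bibitem{NS} K. Nakanishi and W. Schlag, \emph{Global dynamics above the ground state energy for the focusing nonlinear Klein-Gordon equation}, J. Differential Equations 250 (2011), 2299--2333.

\bibitem{Pillai} M. Pillai, \emph{Global, non-scattering solutions to the quintic, focusing semilinear wave equation on $\R^{1+3}$}, arXiv:2108.12024.

\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011), 471--546.

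\bibitem{Roy} T. Roy, \emph{Global dynamics above the ground state energy for the energy-critical Klein-Gordon equation}, arXiv:2205.11497.

\end{thebibliography}

\end{document}
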